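# A dichotomy for subquotients and the dual of Banach's homogeneous space problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ferenczi sought a version of Gowers's dichotomy for quotients of subspaces, and obtained one in which only certain quotients are allowed. We remove this restriction for reflexive spaces: every reflexive Banach space has a subquotient which either has an unconditional basis or has no decomposable subquotient. The proof rests on a Ramsey theorem for pairs of subspaces, one in the space and one in its dual. We then prove a dichotomy for quotients of spaces of nontrivial type, and deduce that $\ell_2$ is the only separable Banach space isomorphic to all its infinite-dimensional quotients.

## 1. Introduction

This paper asks what becomes of the results of Gowers [G] when quotients are allowed. Our main theorem answers, for reflexive spaces, a question left open by Ferenczi [F2]. A second dichotomy settles the dual form of Banach's homogeneous space problem. In this section we state the two problems and reduce the second to that dichotomy.

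Scalars are real. Spaces, subspaces and quotients are complete and infinite-dimensional unless we say otherwise, though the kernel of a quotient may have any dimension. A *subquotient* is a quotient of a subspace or, equivalently, a subspace of a quotient. A space is *decomposable* if it is a topological direct sum of two subspaces, and *hereditarily indecomposable* (HI) if it has no decomposable subspace. Our starting point is the following result from [G].

**Theorem 1.1** (Gowers). *Every Banach space has a subspace which either has an unconditional basis or is HI.*

The second alternative says little about quotients. For example, $\ell_2$ is a quotient of a reflexive HI space [AF]. Ferenczi [F1] called a space *quotient hereditarily indecomposable* (QHI) if it has no decomposable subquotient, and showed that such spaces exist. The natural analogue of Theorem 1.1 is then the statement that every space has a subquotient which has an unconditional basis or is QHI.

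The closest result we know is Ferenczi's theorem in [F2], where QHI is replaced by the *restricted* QHI property. This concerns a space $W$ with a basis, and requires $W/Z$ to be HI only when $Z$ is spanned by successive finite-dimensional blocks of that basis. Whether the restriction can be removed was left open, even for reflexive spaces. We shall prove the following.

**Theorem 1.2.** *Every reflexive Banach space has a subquotient which either has an unconditional basis or is QHI.*

The two alternatives exclude each other, and both are self-dual. Thus in the second case the subquotient, its dual and all their quotients are HI. The conclusion clearly extends to any space with a subquotient that is reflexive or isomorphic to $c_0$ or $\ell_1$. We do not settle the question for spaces with no such subquotient.

The second problem concerns quotients alone. Gowers [G] and Komorowski and Tomczak-Jaegermann [KT] showed that a space isomorphic to all its subspaces is isomorphic to $\ell_2$. Is the same true of a separable space isomorphic to all its quotients? For reflexive spaces this follows by duality. In general the hypothesis controls only the weak\*-closed subspaces of the dual, and an HI subspace of the dual may have a much larger weak\* closure. We have not found the general case treated in the literature.

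We need two further results. Recall that $X$ has *nontrivial type* if it does not contain the spaces $\ell_1^n$ uniformly, and that this holds for $X$ if and only if it holds for $X^*$. It does not imply reflexivity [J].

**Theorem 1.3.** *Every separable Banach space of nontrivial type has a quotient which either has an unconditional basis or has an HI dual.*

**Proposition 1.4.** *A Banach space with a basis and with trivial type has a quotient without the approximation property.*

The proposition is a dual form of a theorem of Szankowski [S]. It is proved by his method in the appendix.

**Theorem 1.5.** *A separable Banach space which is isomorphic to all its quotients is isomorphic to $\ell_2$.*

*Proof.* Let $X$ be such a space. It has a quotient with a basis [JR], so $X$ and all its quotients have bases. By Proposition 1.4, $X$ has nontrivial type. By Theorem 1.3, either $X$ has an unconditional basis or $X^*$ is HI.

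Since $X$ is isomorphic to its quotient by a line, $X^*$ is isomorphic to a hyperplane of itself. No HI space is isomorphic to a proper subspace [GM], so $X$ has an unconditional basis. It contains neither $c_0$ nor $\ell_1$, so it is reflexive by James's theorem [LT, I, 1.c.12]. Every subspace of $X^*$ is therefore the dual of a quotient of $X$, and hence isomorphic to $X^*$. By [G] and [KT], $X^*$ is isomorphic to $\ell_2$. ∎

The idea we take from [G] is that a Ramsey argument can work without a pigeonhole principle. One diagonalizes until every finite position is either accepted or rejected, and this shows that what can be done in each subspace can also be done using any two subspaces in turn. The method goes back to Galvin and Prikry [GP]. Our version is nearest to Maurey's proof of Theorem 1.1 [M], and a different adaptation, to special families of subspaces, is given in [CRF].

Subquotients raise two new difficulties. The norm changes each time one passes to a further subquotient, and a kernel need not be close to a block subspace. We deal with both by measuring all norms in $X$ and $X^*$ during the Ramsey argument, so that each move consists of a vector and a functional. The quotient norm is recovered only once, at the end, by weak compactness.

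## 2. Further definitions and a Ramsey theorem

In this section and the next, $X$ is separable and reflexive, so $X^*$ is separable too. Closed linear subspaces may here have any dimension. Write $E\lesssim F$ if $E\cap F$ has finite codimension in $E$, that is, if $E$ is contained in the sum of $F$ and a finite-dimensional space. This relation is transitive and is reversed by taking annihilators.

A *pair* $(A,B)$ consists of closed subspaces $A\subset X$ and $B\subset X^*$ such that $B_\perp\lesssim A$ holds and $A\lesssim B_\perp$ fails. We write $(A',B')\lesssim(A,B)$ if $A'\lesssim A$ and $B'\lesssim B$. Two pairs are *equivalent* if this holds in both directions. Replacing $A$ and $B$ by closed subspaces of finite codimension gives an equivalent pair.

A pair is *exact* if $B_\perp\subset A$. The exact pairs are those of the form $(A,Z^\perp)$ where $A/Z$ is a subquotient of $X$. Every pair $(A,B)$ is equivalent to the exact pair $(A+B_\perp,B)$.

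We shall use the following diagonalization three times.

**Lemma 2.1.** *If $p_1,p_2,\dots$ are pairs with $p_{n+1}\lesssim p_n$ for every $n$, then there is an exact pair $p$ with $p\lesssim p_n$ for every $n$.*

*Proof.* We may assume that each $p_n=(A_n,Z_n^\perp)$ is exact. Then $A_n\lesssim A_k$ and $Z_k\lesssim Z_n$ whenever $k\le n$. We choose vectors $x_n$, functionals $f_n$ and closed finite-codimensional subspaces $Z_n'\subset Z_n$ inductively.

At stage $n$, let $N$ be the span of $Z_n$, the spaces $Z_k'$ with $k<n$, and the vectors $x_k$ with $k<n$. This is a finite-dimensional extension of $Z_n$, so it is closed. It does not contain $A_1\cap\dots\cap A_n$, which has finite codimension in $A_n$. Choose $x_n$ in this intersection and $f_n\in N^\perp$ with $f_n(x_n)=1$, and put
$$Z_n'=Z_n\cap\bigcap_{k<n}(A_k\cap\ker f_k).$$

Let $Z$ be the closed span of all the $Z_n'$, and let $A$ be the closed span of $Z$ and all the $x_n$. Each $f_n$ vanishes on $Z$ and on $x_1,\dots,x_{n-1}$, so $A/Z$ is infinite-dimensional.

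Now fix $k$. Clearly $Z_k\lesssim Z$. If $n\ge k$, then $x_n$ and $Z_n'$ lie in $A_k$. If $n<k$, then $Z_n'\lesssim Z_k\subset A_k$. Hence $A\lesssim A_k$, and $p=(A,Z^\perp)$ is as required. ∎

Let $\mathbb E=X\oplus X^*\oplus\mathbb R$, with the maximum norm, and let $D$ be its open unit ball. A *fork* in a pair $p$ is a triple $\phi=(U,V,B)$ such that $(U,B)$ and $(V,B)$ are pairs, both $\lesssim p$. We put
$$M(\phi)=\{(u+v,\ f,\ f(u-v)) : u\in U,\ v\in V,\ f\in B\}\subset\mathbb E .$$
The example to keep in mind is $(U,V,Z^\perp)$, where $U/Z\oplus V/Z$ is a decomposable subquotient.

An open set $\Omega\subset\mathbb E$ is *stable* for a pair $(A,B)$ if, for every $s\in\Omega$, there are a neighbourhood $O$ of $s$ and closed finite-codimensional subspaces $A_s\subset A$ and $B_s\subset B$ such that
$$O+(a,b,\varepsilon\, b(a))\subset\Omega\qquad(a\in A_s,\ b\in B_s,\ \varepsilon=\pm1).$$
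This can be read as a game. One player names finite-codimensional subspaces of $A$ and $B$. The other picks $a$ and $b$ from them, together with a sign, and adds $(a,b,\varepsilon\,b(a))$ to a running total. If $\Omega$ is stable and contains $0$, the first player can keep the total in $\Omega$ for ever.

**Theorem 2.2.** *Let $\sigma$ be any subset of $\mathbb E$ and let $p$ be a pair. Then there is an exact pair $q\lesssim p$ for which one of the following holds.*

(i) *The set $D+M(\phi)$ meets $\sigma$ for every fork $\phi$ in $q$.*

(ii) *There is an open set $\Omega$ which contains $0$, is disjoint from $\sigma$, and is stable for $q$.*

*Proof.* Say that a fork $\phi$ *blocks* an open set $O$ if $O+M(\phi)$ is disjoint from $\sigma$. A pair $r$ *accepts* $O$ if no fork in $r$ blocks $O$. It *rejects* $O$ if no pair $r'\lesssim r$ accepts $O$. Both properties pass from $r$ to every $r'\lesssim r$, and for any $r$ and $O$ some $r'\lesssim r$ has one of them.

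Fix a countable base $\mathcal O$ for $\mathbb E$ that includes $D$. By Lemma 2.1 there is an exact pair $p'\lesssim p$ which, for each $O\in\mathcal O$, either accepts or rejects $O$. If it accepts $D$, then (i) holds with $q=p'$.

Otherwise, let $\Omega$ be the union of the members of $\mathcal O$ that $p'$ rejects. Then $0\in\Omega$. A rejected set is blocked by some fork $\phi$, and $0\in M(\phi)$, so $\Omega\cap\sigma=\emptyset$. Notice also that $\Omega$ contains every open set $G$ that is blocked by a fork in $p'$. Indeed, each basic subset of $G$ is blocked by the same fork, so it is not accepted, and is therefore rejected.

We claim that if $p'$ rejects $O$, if $r\lesssim p'$ and if $\varepsilon=\pm1$, then there is a pair $(A',B')\lesssim r$ with
$$O+(a,b,\varepsilon\,b(a))\subset\Omega\qquad(a\in A',\ b\in B').\tag{1}$$
To see this, take a fork $\phi=(U,V,B')$ in $r$ that blocks $O$. Let $A'=U$ if $\varepsilon=1$ and $A'=V$ if $\varepsilon=-1$. Given $a\in A'$ and $b\in B'$, consider
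$$\phi'=(U\cap\ker b,\ V\cap\ker b,\ \{f\in B':f(a)=0\}),$$
which is again a fork in $p'$. If $u$, $v$ and $f$ belong to its three components, then
$$(a,b,\varepsilon\,b(a))+(u+v,f,f(u-v))=\bigl(a+u+v,\ b+f,\ (b+f)(\varepsilon a+u-v)\bigr),$$
and this lies in $M(\phi)$. Thus $\phi'$ blocks the open set $O+(a,b,\varepsilon\,b(a))$, which proves (1).

Apply the claim successively to the countably many choices of a rejected $O\in\mathcal O$ and a sign, obtaining a decreasing sequence of pairs. Let $q=(A,B)$ be an exact pair below all of them. For each choice, (1) holds for all $a$ and $b$ in suitable finite-codimensional subspaces of $A$ and $B$. Intersecting the subspaces obtained for the two signs shows that $\Omega$ is stable for $q$. ∎

## 3. A dichotomy for subquotients

For $C>0$ put
$$\sigma_C=\{(x,f,t)\in\mathbb E:\ \|x\|<1,\ \|f\|<1,\ |t|>C\}.$$
Our task is to turn alternative (ii) of Theorem 2.2, for $\sigma=\sigma_C$, into an unconditional basic sequence in a subquotient. First we restate stability in terms of the weak topology. By a *weak neighbourhood* we mean a convex, symmetric, weakly open subset of $X\oplus X^*$ containing $0$.

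**Lemma 3.1.** *Let $\Omega$ be stable for $(A,B)$ and let $s\in\Omega$. There is a weak neighbourhood $N_s$ such that $s+(a,b,\pm b(a))\in\Omega$ whenever $(a,b)\in N_s\cap(A\times B)$ and $\|a\|,\|b\|\le1$.*

*Proof.* Take $O$, $A_s$ and $B_s$ from the definition of stability, and choose $0<\eta<1$ with $s+4\eta D\subset O$. The quotient maps $A\to A/A_s$ and $B\to B/B_s$ have finite rank. So we can choose $N_s$ such that, for $(a,b)$ as in the statement, there are $a'\in A_s$ and $b'\in B_s$ with $\|a-a'\|<\eta$ and $\|b-b'\|<\eta$. Then $|b(a)-b'(a')|\le3\eta$, so
$$s+(a,b,\pm b(a))\in O+(a',b',\pm b'(a'))\subset\Omega.\qquad∎$$

In the next proof we cut a vector and a functional simultaneously into legal moves. This is a basis-free relative of the blocking technique of Johnson and Zippin [JZ].

**Proposition 3.2.** *Let $(A,Z^\perp)$ be an exact pair. Suppose that some open set $\Omega$ contains $0$, is disjoint from $\sigma_C$, and is stable for this pair. Then $A/Z$ contains an unconditional basic sequence.*

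*Proof.* Write $B=Z^\perp$ and $W=A/Z$, and let $\pi:A\to W$ be the quotient map. The elements of $B$ act on $W$, and each functional on $W$ comes from an element of $B$ with the same norm. The set
$$K=\{(x,f)\in A\times B:\ \|x\|\le1/3,\ \|f\|\le1/3\}$$
is weakly compact. Given $h_i=(x_i,f_i)\in K$ for $0\le i\le n$, and signs $\varepsilon_1,\dots,\varepsilon_n$, define
$$s(h_0,\dots,h_n;\varepsilon)=\Bigl(x_n-x_0,\ f_n-f_0,\ \sum_{i=1}^n\varepsilon_i\,(f_i-f_{i-1})(x_i-x_{i-1})\Bigr).$$
When $n=0$ this is $0$.

We construct unit vectors $w_1,w_2,\dots$ in $W$, closed finite-codimensional subspaces $W_0\supset W_1\supset\cdots$ of $W$, and finite sets $H_0,H_1,\dots\subset K$. Stage $n$ has three steps.

*Step 1.* If $n=0$, put $E_0=\{0\}$, $W_0'=W$ and $P_0=0$. If $n\ge1$, choose a unit vector $w_n\in W_{n-1}$ and let $E_n$ be the span of $w_1,\dots,w_n$. Choose a closed finite-codimensional $W_n'\subset W_{n-1}$ such that $\|e\|\le2\|e+w\|$ for all $e\in E_n$ and $w\in W_n'$. Let $P_n$ be a bounded projection of $W$ onto $E_n$ that vanishes on $W_n'$.

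*Step 2.* Let $K_n=\{(x,f)\in K:\pi x\in E_n\}$. For each $h\in K_n$, choose a weak neighbourhood $G_n(h)$ with the following properties.

(a) $G_n(h)\subset\frac12N_s$ for every $s\in\Omega$ of the form $s(h_0,\dots,h_{n-1},h;\varepsilon)$ with $h_i\in H_i$ for $i<n$.

(b) If $n\ge1$, then $G_n(h)\subset G_{n-1}(h')$ for every $h'\in H_{n-1}$.

(c) If $n\ge1$ and $(y,g)\in G_n(h)\cap(A\times B)$, then $\|P_n\pi y\|\le2^{-n}$ and $|g(w_n)|\le2^{-n}$.

This is possible because there are only finitely many conditions for each $h$. Since $K_n$ is weakly compact, there is a finite set $H_n\subset K_n$ such that the sets $h+G_n(h)$, for $h\in H_n$, cover $K_n$.

*Step 3.* As $W'$ runs over the closed finite-codimensional subspaces of $W$, the sets $\{(x,f)\in K:\pi x\in E_n+W'\}$ form a downward directed family of weakly compact sets with intersection $K_n$. So we can choose $W_n\subset W_n'$ such that
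$$\{(x,f)\in K:\pi x\in E_n+W_n\}\subset\bigcup_{h\in H_n}\bigl(h+G_n(h)\bigr).\tag{2}$$
We also require $f$ to vanish on $W_n$ whenever $(x,f)\in H_n$. This completes stage $n$.

By Step 1, $(w_n)$ is a basic sequence with constant at most 2. Let $w=\sum_{i=1}^ma_iw_i$ have norm less than $1/3$, so that $|a_i|\le4/3$ for each $i$. Fix signs $\varepsilon_1,\dots,\varepsilon_m$, and let $f\in B$ have norm at most $1/3$. Choose $x\in A$ with $\pi x=w$ and $\|x\|\le1/3$. For $0\le n\le m$ we have $w\in E_n+W_n$, so (2) gives $h_n=(x_n,f_n)\in H_n$ with
$$(x,f)-h_n\in G_n(h_n).$$

Put $s_n=s(h_0,\dots,h_n;\varepsilon_1,\dots,\varepsilon_n)$. We show by induction that $s_n\in\Omega$, starting from $s_0=0$. If $s_n\in\Omega$ and $n<m$, then (b) and (a) give
$$h_{n+1}-h_n\in G_n(h_n)-G_{n+1}(h_{n+1})\subset2G_n(h_n)\subset N_{s_n}.$$
Both components of $h_{n+1}-h_n$ have norm at most $2/3$, so $s_{n+1}\in\Omega$ by Lemma 3.1.

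In particular $s_m\notin\sigma_C$. Its first two coordinates have norm at most $2/3$, and therefore
$$\Bigl|\sum_{i=1}^m\varepsilon_i\,(f_i-f_{i-1})(x_i-x_{i-1})\Bigr|\le C.\tag{3}$$

It remains to identify the terms of this sum. Let $d_i=\pi x_i-\sum_{k\le i}a_kw_k$. Then $d_i=P_i\pi(x_i-x)$, so $\|d_i\|\le2^{-i}$ by (c), and
$$\pi(x_i-x_{i-1})=a_iw_i+d_i-d_{i-1}.$$
Moreover, $f_{i-1}(w_i)=0$ by Step 3, and $|f_i(w_i)-f(w_i)|\le2^{-i}$ by (c). Hence
$$\bigl|(f_i-f_{i-1})(x_i-x_{i-1})-a_if(w_i)\bigr|\le\tfrac43\,2^{-i}+\tfrac23\,(2^{-i}+2^{1-i})<4\cdot2^{-i}.$$
Together with (3), this gives $|f(\sum\varepsilon_ia_iw_i)|\le C+4$. Taking the supremum over $f$ and using homogeneity, we obtain
$$\Bigl\|\sum\varepsilon_ia_iw_i\Bigr\|\le9(C+4)\Bigl\|\sum a_iw_i\Bigr\|$$
for all coefficients and all signs. ∎

Let us call a fork $(U,V,B)$ a *$C$-fork* if $|f(u-v)|\le C\|f\|\,\|u+v\|$ for all $u\in U$, $v\in V$ and $f\in B$.

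**Corollary 3.3.** *Suppose that no subquotient of $X$ has an unconditional basis. Then for every pair $p$ and every $C>0$ there is a pair $q\lesssim p$ in which there is no $C$-fork.*

*Proof.* Apply Theorem 2.2 with $\sigma=\sigma_{4C+1}$. Proposition 3.2 rules out alternative (ii). So for every fork $(U,V,B)$ in $q$ there are $u\in U$, $v\in V$ and $f\in B$ with $\|u+v\|<2$, $\|f\|<2$ and $|f(u-v)|>4C$. Thus it is not a $C$-fork. ∎

*Proof of Theorem 1.2.* Passing to a subspace, we may assume that $X$ is separable. Suppose that no subquotient has an unconditional basis. Start with $p_0=(X,X^*)$, and use Corollary 3.3 to choose pairs $p_n\lesssim p_{n-1}$ such that there is no $n$-fork in $p_n$. By Lemma 2.1 there is an exact pair $p=(A,Z^\perp)$ below all of them. There is no $C$-fork in $p$ for any $C$.

We claim that $A/Z$ is QHI. A decomposable subquotient of it would have the form $U/Z'\oplus V/Z'$, where $Z\subset Z'\subset U\cap V$ and $U+V\subset A$. Let $C$ be the norm of the operator that is the identity on the first summand and minus the identity on the second. For $u\in U$, $v\in V$ and $f\in Z'^\perp$ we would have
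$$|f(u-v)|\le\|f\|\,\|u-v\|_{X/Z'}\le C\|f\|\,\|u+v\|_{X/Z'}\le C\|f\|\,\|u+v\|.$$
So $(U,V,Z'^\perp)$ would be a $C$-fork in $p$, which is a contradiction. ∎

## 4. Spaces where a quotient is enough

We now drop reflexivity and prove Theorem 1.3. We identify the dual of a quotient of $X$ with a subspace of $X^*$. For a space $Y$, write $R(Y)=Y^{**}/Y$, and let $R^k$ denote the $k$th iterate of this operation. It is standard that if $Y$ embeds isomorphically in $Y'$, then $R(Y)$ embeds in $R(Y')$.

We use two known theorems. The first is due to Johnson and Rosenthal ([JR], or [LT, I, 1.b.7]), and the second to Davis, Johnson and Lindenstrauss [DJL].

**Theorem 4.1.** *If $X$ is separable, then every seminormalized weak\*-null sequence in $X^*$ has a subsequence which is the sequence of coordinate functionals of a basis of a quotient of $X$.*

**Theorem 4.2.** *If $R^k(Y)\ne\{0\}$ for every $k$, then $Y$ contains the spaces $\ell_1^n$ uniformly.*

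**Lemma 4.3.** *Let $X$ be separable and let $H$ be a subspace of $X^*$. Then $X$ has a quotient $Q$ with a basis whose coordinate functionals span a subspace $Y$ of $H$, such that either the basis is unconditional or $Y$ is HI.*

*Proof.* By Theorem 1.1, $H$ contains a normalized basic sequence $(g_n)$ which is unconditional or spans an HI space. We may assume that it converges weak\*. Apply Theorem 4.1 to the differences $g_{2n}-g_{2n-1}$. These form a block basis, so they inherit whichever property $(g_n)$ has. Finally, a basis is unconditional if its coordinate functionals are, since their span is norming. ∎

The first half of the next proof is a familiar way of showing that a dual is HI; compare [AT].

**Lemma 4.4.** *Let $Q$ have a basis whose coordinate functionals span an HI space $Y$. Then either $Q^*$ is HI or some subspace of $Q^*$ embeds in $R(Y)$.*

*Proof.* Suppose first that the quotient map $Q^*\to Q^*/Y$ is strictly singular. Then every subspace of $Q^*$ contains a normalized basic sequence whose distance from $Y$ tends to zero. If $Q^*$ contained a direct sum $U\oplus V$, we could choose such sequences $(u_n)$ in $U$ and $(v_n)$ in $V$. After passing to subsequences, the principle of small perturbations would embed $[u_n]\oplus[v_n]$ in $Y$. Hence $Q^*$ is HI.

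Otherwise, some subspace of $Q^*$ embeds in $Q^*/Y$, and it is enough to embed $Q^*/Y$ in $R(Y)$. Let $P_n$ be the basis projections of $Q$. For $f\in Q^*$, the sequence $(P_n^*f)$ is bounded in $Y$. Let $Jf$ be its weak\* limit in $Y^{**}$ along a fixed free ultrafilter. Then $J$ is bounded and linear, and is the identity on $Y$. Each $x\in Q$ defines a functional on $Y$ of norm at most $\|x\|$, on which $Jf$ takes the value $f(x)$. So $\|Jf\|\ge\|f\|$. It follows that $\operatorname{dist}(Jf,Y)\ge\operatorname{dist}(f,Y)$, and $J$ induces the required embedding. ∎

*Proof of Theorem 1.3.* Suppose that no quotient of $X$ has an unconditional basis or an HI dual. Put $H_1=X^*$. Given a subspace $H_j$ of $X^*$, Lemmas 4.3 and 4.4 provide a subspace $Y_j\subset H_j$ and a subspace $H_{j+1}\subset X^*$ that embeds in $R(Y_j)$.

Thus $Y_{j+1}$ embeds in $R(Y_j)$ for every $j$, and so $Y_{k+1}$ embeds in $R^k(Y_1)$ for every $k$. By Theorem 4.2, $Y_1$ contains the spaces $\ell_1^n$ uniformly. This is impossible, since $X^*$ has nontrivial type. ∎

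Theorem 1.5 needs only that $X$ has a separable quotient. That cannot be taken for granted, in view of the recently announced independence of the separable quotient problem [O]. We end this section with the question that our methods leave open.

**Problem 4.5.** Can reflexivity be omitted from Theorem 1.2, or the type hypothesis from Theorem 1.3?

Without reflexivity, the compactness argument of Proposition 3.2 produces points of $X^{**}\oplus X^*$. This space need not be separable, whereas the proof of Theorem 2.2 requires a countable base.

## 5. Appendix

Here we prove Proposition 1.4. The construction is Szankowski's ([S]; see also [LT, II, §1.g]), with a simplified choice of partitions. We need to check that it can be carried out in $X^*$ in such a way that the predual fails the approximation property.

We index by binary strings of length at least 3. The *type* of a string consists of its length modulo 3 and its last two digits, so there are twelve types. Label the residue classes of $\mathbb N$ modulo 12 as $J_\tau$, one for each type $\tau$. The *window* of a string of length $n$ and type $\tau$ is $J_\tau\cap[1,n-3]$.

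Two strings of the same length and type belong to the same *block* if they agree on their window, and to the same *cell* if they agree off it. Distinct members of a cell lie in distinct blocks. A cell of strings of length $n$ has at least $2^{n/12-2}$ members. Let $F_n$ be the space of real functions on the strings of length $n$, normed as the $\ell_1$-sum of the Euclidean spaces on the blocks. It embeds isometrically in $L_1$.

Let $X$ have trivial type and a basis with constant $\kappa$. Then $X^*$ contains the spaces $\ell_1^n$ uniformly. Applying the adjoints of the basis projections, we see that the span of the coordinate functionals does too. Hence so does each of its tails, with constant as close to 1 as we wish. We can therefore find $e_s\in X^*$ such that
$$\|a\|_{F_n}\le\Bigl\|\sum_{|s|=n}a_se_s\Bigr\|\le4\|a\|_{F_n},$$
where the $e_s$ with $|s|=n$ are supported in an interval $I_n$, and $I_3<I_4<\cdots$.

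Let $\varphi$ be a functional on $F_n$. Extend it from this copy of $F_n$ to $X^*$ by the Hahn–Banach theorem, and then restrict to the coordinates in $I_n$. This gives a vector in $X$, of norm at most $2\kappa\|\varphi\|$, which represents $\varphi$ on the copy of $F_n$ and annihilates all the other copies.

Now put
$$z_s=e_{s0}-e_{s1}+\sum_{a,b\in\{0,1\}}e_{sab},\qquad Q=X\Big/\bigcap_s\ker z_s .$$
The $z_s$ belong to $Q^*$ and separate the points of $Q$. Let $e_s^\#\in Q$ be the image of a vector representing the $s$th coordinate functional of $F_{|s|}$. Define
$$z_s^\#=\tfrac12\bigl(e_{s0}^\#-e_{s1}^\#\bigr)=\tfrac14\sum_{a,b}e_{sab}^\# .$$
The two expressions agree because $z_t$ takes the value $\delta_{st}$ on each. In particular, $Q$ is infinite-dimensional.

Consider the tensors
$$\beta_n=2^{-n}\sum_{|s|=n}z_s^\#\otimes z_s\in Q\otimes Q^*,$$
each of which has trace 1. Use the first expression for $z_s^\#$ in $\beta_n$ and the second in $\beta_{n-1}$. For $n\ge4$ this gives
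$$\beta_n-\beta_{n-1}=2^{-n-1}\sum_{|s|=n-1}\ \sum_{a,b}e_{sab}^\#\otimes y_{sab},\qquad y_{sab}=(-1)^bz_{sa}-z_s .$$
The coefficient of $e_{sab}$ in $y_{sab}$ is zero. Thus $y_{sab}=\sum_w\lambda_we_{sw}$, where $w\ne ab$ runs over words of length 1, 2 or 3. The $\lambda_w$ do not depend on $s$, and $\sum|\lambda_w|\le12$.

Let $\Gamma$ be a cell of $m$ strings of length $n+1$ and type $\tau$, and let $(\theta_k)_{k\in\Gamma}$ be signs. Since the members of $\Gamma$ lie in distinct blocks,
$$\Bigl\|\sum_{k\in\Gamma}\theta_ke_k^\#\Bigr\|\le2\kappa .$$
The members $sab$ of $\Gamma$ all have the same last three digits. So for each $w$ as above, the $m$ strings $sw$ have a common type $\tau'$, and $\tau'\neq\tau$. They differ only at positions in $J_\tau$, which is disjoint from $J_{\tau'}$, so they lie in a single block. It follows that
$$\Bigl\|\sum_{k\in\Gamma}\theta_ky_k\Bigr\|\le48\sqrt m .$$
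Averaging over the signs shows that $\sum_{k\in\Gamma}e_k^\#\otimes y_k$ has projective norm at most $96\kappa\sqrt m$. Summing over the cells, whose sizes add up to $2^{n+1}$, we obtain
$$\|\beta_n-\beta_{n-1}\|_{Q\hat\otimes Q^*}\le192\,\kappa\,2^{-(n+1)/24}.$$

Therefore $(\beta_n)$ converges in $Q\hat\otimes Q^*$ to a tensor $\beta$ of trace 1. The $z_s^\#$ and $z_s$ are bounded, and $\max_{|s|=n}|z_s(x)|\to0$ for each $x\in Q$, because the supports of the $z_s$ tend to infinity. Hence $\beta$ induces the zero operator on $Q$. By Grothendieck's criterion [LT, I, 1.e.4], $Q$ fails the approximation property. ∎

## References

[AF] S. A. Argyros and V. Felouzis, Interpolating hereditarily indecomposable Banach spaces, *J. Amer. Math. Soc.* **13** (2000), 243–294.

[AT] S. A. Argyros and A. Tolias, Methods in the theory of hereditarily indecomposable Banach spaces, *Mem. Amer. Math. Soc.* **170** (2004), no. 806.

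[CRF] W. Cuellar Carrera, N. de Rancourt and V. Ferenczi, Local Banach-space dichotomies and ergodic spaces, arXiv:2005.06458.

[DJL] W. J. Davis, W. B. Johnson and J. Lindenstrauss, The $\ell_1^n$ problem and degrees of non-reflexivity, *Studia Math.* **55** (1976), 123–139.

[F1] V. Ferenczi, Quotient hereditarily indecomposable Banach spaces, *Canad. J. Math.* **51** (1999), 566–584.

[F2] V. Ferenczi, A Banach space dichotomy theorem for quotients of subspaces, *Studia Math.* **180** (2007), 111–131.

[GP] F. Galvin and K. Prikry, Borel sets and Ramsey's theorem, *J. Symbolic Logic* **38** (1973), 193–198.

[G] W. T. Gowers, An infinite Ramsey theorem and some Banach-space dichotomies, *Ann. of Math.* **156** (2002), 797–833.

[GM] W. T. Gowers and B. Maurey, The unconditional basic sequence problem, *J. Amer. Math. Soc.* **6** (1993), 851–874.

[J] R. C. James, A nonreflexive Banach space that is uniformly nonoctahedral, *Israel J. Math.* **18** (1974), 145–155.

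[JR] W. B. Johnson and H. P. Rosenthal, On $w^*$-basic sequences and their applications to the study of Banach spaces, *Studia Math.* **43** (1972), 77–92.

[JZ] W. B. Johnson and M. Zippin, Subspaces and quotient spaces of $(\sum G_n)_{\ell_p}$ and $(\sum G_n)_{c_0}$, *Israel J. Math.* **17** (1974), 50–55.

[KT] R. A. Komorowski and N. Tomczak-Jaegermann, Banach spaces without local unconditional structure, *Israel J. Math.* **89** (1995), 205–226; erratum, **105** (1998), 85–92.

[LT] J. Lindenstrauss and L. Tzafriri, *Classical Banach Spaces* I and II, Springer, 1977 and 1979.

[M] B. Maurey, A note on Gowers' dichotomy theorem, in *Convex Geometric Analysis*, MSRI Publ. **34**, Cambridge Univ. Press, 1999, 149–157.

[O] OpenAI, Relative independence of the separable quotient problem, preprint, 2026.

[S] A. Szankowski, Subspaces without the approximation property, *Israel J. Math.* **30** (1978), 123–129.
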